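\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{cnd}[thm]{Condition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\UU}{\mathscr{U}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\amon}{\alpha_{\mathrm{mon}}}
\newcommand{\aags}{\alpha_{\mathrm{AGS}}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
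\newcommand{\bH}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\bs}{\bar\sigma}

\title{Capacity upper and lower bounds for the Hopfield model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Hopfield model with $N$ spins and $\alpha N$ random binary patterns. Its \emph{capacity} $\alpha_c$ is the largest load at which, for some temperature, the patterns are surrounded by free energy barriers of order $N$. Amit, Gutfreund and Sompolinsky (1985) predicted $\alpha_c\approx0.138$. We prove that $0.1381\le\alpha_c\le0.1383$. The main result is the upper bound. It holds at every temperature, including zero, and needs no assumption on replica symmetry breaking. The lower bound comes from conditioning on a TAP state, an idea that Ding and Sun (2018) applied to the Ising perceptron. We construct the state by iteration and apply the conditional second moment method. For the upper bound we extract a similar state from the Gibbs measure, and show that it solves the same fixed point equations with $\tanh$ replaced by an unknown monotone function. No monotone function permits a load of $0.1383$. All numerical estimates can be checked by hand.
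\end{abstract}

\maketitle

\section{Introduction}

\noindent The \emph{Hopfield model} \cite{Hop82} is defined as follows. Let $\xi^1,\ldots,\xi^{\lfloor\alpha N\rfloor}$ be independent uniform elements of $\{-1,+1\}^N$, called patterns. A configuration $\sigma\in\{-1,+1\}^N$ has energy $-\mathcal{E}(\sigma)$, where
\[\mathcal{E}(\sigma)\equiv\frac1{2N}\sum_\mu(\xi^\mu\cdot\sigma)^2.\]
For a set $A$ of configurations and $\beta\in(0,\infty)$, let
\[F_\beta(A)\equiv\frac1{\beta N}\log\sum_{\sigma\in A}e^{\beta\mathcal{E}(\sigma)},\qquad F_\infty(A)\equiv\max_{\sigma\in A}\frac{\mathcal{E}(\sigma)}N.\]
For $\delta\in(0,1/2)$, let $B^\mu_\delta$ be the Hamming ball of radius $\lfloor\delta N\rfloor$ around $\xi^\mu$, and $S^\mu_\delta\subseteq B^\mu_\delta$ its boundary sphere. The \emph{barrier} at this radius is
\[\Delta^\mu_{\beta,\delta}\equiv F_\beta(B^\mu_\delta)-F_\beta(S^\mu_\delta)\ge0.\]
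We say that the model \emph{retrieves} at $(\alpha,\beta)$ if there are $\delta\in(0,1/2)$ and $c>0$ such that $\min_\mu\Delta^\mu_{\beta,\delta}\ge c$ with high probability. In that case Glauber dynamics, started from equilibrium inside a ball, stays there for an exponentially long time. The \emph{capacity} $\alpha_c$ is the supremum of the loads $\alpha$ at which the model retrieves for some $\beta\in(0,\infty]$.

Amit, Gutfreund and Sompolinsky \cite{AGS85,AGS87} computed the retrieval phase by the replica method. Assuming replica symmetry, they found that at zero temperature it ends at $\aags\doteq0.13791$. Their solution is unstable at very low temperature, and the size of the correction has been disputed. Crisanti, Amit and Gutfreund \cite{CAG86} reported $0.144$ after one step of symmetry breaking. Steffan and K\"uhn \cite{SK94} found $0.138186$ after one step and $0.138187$ after two. Naef and Canning \cite{NC92} observed that even the replica symmetric phase boundary extends slightly past $\aags$ at positive temperature.

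Rigorous work has mostly concerned lower bounds. Newman \cite{New88} proved that barriers exist at zero temperature for $\alpha\le0.056$. This was improved to $0.071$ by Loukianova \cite{Lou94} and to $0.08$ by Talagrand \cite{Tal98}. Feng, Shcherbina and Tirozzi \cite{FST01} obtained $0.113$ for a related notion of capacity. Stojnic \cite{Sto24}, with gaussian variables in place of the non-retrieved patterns, obtained $0.1295$ for Newman's notion. He also recovered the values of \cite{AGS85,SK94} as the first two levels of a hierarchy of approximations. In the other direction, Loukianova \cite{Lou97} showed that for large $\alpha$ there are no local minima very near a pattern. Variational formulas for the unconstrained free energy were recently proved for gaussian patterns \cite{CCM26} and for binary patterns \cite{ABCHIM26}. We know of no earlier proof of an upper bound on $\alpha_c$ close to the predicted value. Our main result is the following.

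\begin{thm}\label{t:main}
The capacity of the Hopfield model satisfies $0.1381\le\alpha_c\le0.1383$. More precisely:
\begin{enumerate}[a.]
\item If $\alpha\ge0.1383$, then $\max_\mu\Delta^\mu_{\beta,\delta}\to0$ in probability, for every $\beta\in(0,\infty]$ and every $\delta\in(0,1/2)$.
\item If $0<\alpha\le0.1381$, then the model retrieves at some finite $\beta$, with $\delta<0.02$.
\end{enumerate}
\end{thm}

\noindent Thus the prediction $0.138$ is correct to three decimals, the value $0.144$ is not, and $\alpha_c$ is strictly larger than $\aags$. Newman's definition asks that the energy on $S^\mu_\delta$ exceed the energy of $\xi^\mu$ itself by $cN$. This implies $\Delta^\mu_{\infty,\delta}\ge c$, so part~a bounds that capacity as well.

We now give the formula behind both numbers. Throughout, $z$ is a standard gaussian, with density $\varphi$ and distribution function $\Phi$. Let $\Theta$ be the set of bounded, odd, nondecreasing functions $\theta:\R\to\R$ that are not identically zero. For $t>0$ and $\theta\in\Theta$ define
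\begin{equation}\label{e:A}
\sA(t,\theta)\equiv\frac{\big(\E[(t^{-1}-z)\,\theta(t+z)]\big)_+^2}{\E[\theta(t+z)^2]},\qquad
\amon\equiv\sup_{t>0}\,\sup_{\theta\in\Theta}\sA(t,\theta).
\end{equation}
Heuristically, $\sA(t,\theta)$ is the load at which neurons with response $\theta$ sustain a signal-to-noise ratio $t$; compare the equations of Shiino and Fukai \cite{SF92} for analogue networks. In this notation $\aags=\sup_t\sA(t,\sgn)$.

\begin{thm}\label{t:upper}
If $\alpha>\amon$, then $\max_\mu\Delta^\mu_{\beta,\delta}\to0$ in probability for all $\beta\in(0,\infty]$ and $\delta\in(0,1/2)$.
\end{thm}

\noindent For the converse we use $\theta_\tau(x)\equiv\tanh(x/\tau)$. Given $\alpha,t,\tau>0$, let $h\equiv t/\tau$, $\rho\equiv1/\tau^2$, $H\equiv h+\rho^{1/2}z$, and
\begin{equation}\label{e:params}
m\equiv\E\tanh H,\quad q\equiv\E\tanh^2H,\quad v\equiv1-q,\quad
\kappa\equiv\Big(\frac{\rho}{\alpha q}\Big)^{1/2},\quad\frac1\beta\equiv v+\frac1\kappa,\quad
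\gamma\equiv\E\Big[\frac{\tanh H}{H}\sech^2H\Big].
\end{equation}

\begin{cnd}\label{c:second}
We have $\kappa v<1$, and $\lambda\equiv-\alpha v^{-2}\log(1-\kappa^2v^2)$ satisfies $\lambda\gamma<1$.
\end{cnd}

\begin{thm}\label{t:lower}
Suppose that $\alpha<\sA(t,\theta_\tau)$ and that Condition~\ref{c:second} holds. Then the model retrieves at the value $\beta$ in \eqref{e:params}, and $\delta$ can be taken arbitrarily close to $(1-m)/2$.
\end{thm}

\begin{ppn}\label{p:numbers}
We have $\amon<0.1383$. For $\tau=0.075$ and every $\alpha\in(0,0.1381]$, there is a $t$ for which the hypotheses of Theorem~\ref{t:lower} hold and $m>0.96$.
\end{ppn}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Substitute Proposition~\ref{p:numbers} into Theorems~\ref{t:upper} and~\ref{t:lower}.
\end{proof}

\noindent The lower bound uses the idea of Ding and Sun \cite{DS18}, found independently by Bolthausen \cite{Bol19}. Samples from a magnetized Gibbs measure share a random component, the TAP state, which spoils moment calculations. One should therefore condition on it. In Section~\ref{s:tap} we do this as in \cite{DS18}: we build the state by iteration, and apply the second moment method to a slice of the cube around it.

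An upper bound must also cover temperatures where replica symmetry fails, and there we do not know which iteration to run. In Section~\ref{s:root} we instead condition on the gaussian field shared by all replicas, which sits at the root of their ultrametric tree. The conditional mean of a spin given this field is some function $\theta\in\Theta$. Its first and second moments turn out to satisfy the fixed point equations of the TAP iteration, one of them as an inequality in the useful direction. Symmetry breaking affects only the shape of $\theta$, so we never need to determine it.

Section~\ref{s:gauss} reduces the problem to gaussian patterns. Sections~\ref{s:overlap} and~\ref{s:sphere} contain auxiliary results. Theorems~\ref{t:upper} and~\ref{t:lower} are proved in Section~\ref{s:conclusion}, and Proposition~\ref{p:numbers} in Section~\ref{s:numbers}.

\begin{rmk}
Several other ideas are borrowed. Bounding the conditional second moment by a subgaussian estimate follows Brennecke and Yau \cite{BY22}. Fan and Wu \cite{FW24} used the conditional method for orthogonally invariant couplings at high temperature. The interpolation of Section~\ref{s:sphere} is a one-parameter version of an argument of Mourrat \cite{Mou21}. Sections~\ref{s:sphere} and~\ref{s:root} rest on Panchenko's ultrametricity and synchronization theorems \cite{Pan13,Pan15}. Cavity equations for nonconvex models were derived by Chen and Mourrat \cite{CM25}, and TAP equations for ancestor states by Chen, Panchenko and Subag \cite{CPS23}.
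\end{rmk}

\begin{rmk}
We do not identify $\alpha_c$ exactly. The bound $0.1381$ is proved at temperature $1/\beta\approx0.034$, and we do not show that it persists down to zero temperature. The upper bound concerns barriers on spheres around the patterns; it does not exclude glassy traps of other shapes.
\end{rmk}

\noindent We write $|\cdot|$ for the euclidean norm and $\|\cdot\|$ for the operator norm. Constants $c,C>0$ do not depend on $N$ and may change from line to line. Until Section~\ref{s:conclusion}, $\beta$ is finite.

\section{Reduction to gaussian patterns}\label{s:gauss}

\noindent By symmetry we consider $\mu=1$ and assume $\xi^1=\one$. We drop the superscript from $B_\delta$ and $S_\delta$, and write $\bs\equiv N^{-1}\sum_i\sigma_i$. The other patterns form an $M\times N$ matrix $\Xi$ of i.i.d.\ signs, with $M=\lfloor\alpha N\rfloor-1$. Thus
\[\beta\mathcal{E}(\sigma)=\frac{N\beta\bs^2}2+\frac{\beta|\Xi\sigma|^2}{2N}.\]
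We cannot simply replace $\Xi$ by a gaussian matrix, since $\sigma$ may have macroscopic overlap with some rows. These rows will become an external field. For a finite real vector $a$, let $\zeta_i\equiv\beta\sum_\mu a_\mu\varepsilon_{\mu i}$, where the $\varepsilon_{\mu i}$ are i.i.d.\ signs. With $G$ an independent $M\times N$ standard gaussian matrix, define
\begin{equation}\label{e:FF}
\FF(A;M,a)\equiv\frac1N\E\log\sum_{\sigma\in A}\exp\Big\{\frac{N\beta\bs^2}2+\frac{\beta|G\sigma|^2}{2N}+\zeta\cdot\sigma\Big\}.
\end{equation}
Fix $C_0=C_0(\alpha)$ such that each of $\Xi$ and $G$ lies in $D\equiv\{Y:\|Y\|\le C_0N^{1/2}\}$ with probability at least $1-e^{-N}$.

\begin{lem}\label{l:conc}
Let $f$ be a smooth convex function of an $M\times N$ matrix, with $|f(Y)|\le C(N+\|Y\|)^2$ everywhere and $|\nabla f|\le C_1N^{1/2}$ on $D$. Then for $Y=\Xi$ or $Y=G$ and large $N$,
\[\P\big(|f(Y)-\E f(Y)|>\eps N\big)\le e^{-cN},\]
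where $c>0$ depends only on $\eps$ and $C_1$.
\end{lem}

\begin{proof}
The supremum of the tangent planes of $f$ at points of $D$ is convex, is $C_1N^{1/2}$-Lipschitz, and equals $f$ on $D$. Its mean differs from that of $f$ by $o(1)$. Apply to it gaussian concentration, or Talagrand's inequality for convex Lipschitz functions \cite{Tal96}.
\end{proof}

\begin{ppn}\label{p:transfer}
For every $\eps>0$ there are $c>0$ and finite sets $\mathcal{A}_N$ of pairs $(M',a)$ with the following properties. Each pair has $(\alpha-\eps)N\le M'\le M$ and $|a|\le C_0$, and $(M,0)\in\mathcal{A}_N$. For large $N$ and every nonempty deterministic set $A$,
\[\P\bigg(\bigg|\beta F_\beta(A)-\max_{(M',a)\in\mathcal{A}_N}\Big\{\FF(A;M',a)-\frac{\beta|a|^2}2\Big\}\bigg|>\eps\bigg)\le e^{-cN}.\]
\end{ppn}

\begin{proof}
Let $K$ be a large integer; the constants $C$ below do not depend on it. Let $u$ be smooth and even, with $u(0)=0$ and $0\le u''\le\beta$, such that $u''=\beta$ on $[-K,K]$ and $u''=0$ outside $[-K-1,K+1]$. Let $\mathcal{K}$ be the set of $k\in\mathbb{Z}^M$ with $|k|\le C_0N^{1/2}$ whose nonzero entries are at least $K$ in absolute value. Such a $k$ has at most $C_0^2N/K^2$ nonzero entries, and
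\[\#\mathcal{K}\le e^{C_0^2N/K}\Big(1+2\sum_{j\ge K}e^{-j^2/K}\Big)^M\le e^{CN/K}.\]
For $x\in\R^M$ let
\[u_k(x)\equiv\sum_{\mu:k_\mu=0}u(x_\mu)+\beta k\cdot x-\frac{\beta|k|^2}2\le\frac{\beta|x|^2}2.\]
If $|x|\le C_0N^{1/2}$, then some $k\in\mathcal{K}$ gives equality up to $CN/K^2$: round toward zero the entries with $|x_\mu|>K$, and set the others to zero. Let
\[f_k(\Xi)\equiv\log\sum_{\sigma\in A}\exp\Big\{\frac{N\beta\bs^2}2+u_k\Big(\frac{\Xi\sigma}{N^{1/2}}\Big)\Big\}.\]
On $D$ we then have $|N\beta F_\beta(A)-\max_kf_k|\le CN/K$. Each $f_k$ is convex, with $|\nabla f_k|\le2\beta C_0N^{1/2}$ on $D$. The rate in Lemma~\ref{l:conc} is therefore independent of $K$. For large $K$, a union bound shows that $|f_k-\E f_k|\le\eps N/2$ for all $k$, with exponentially high probability.

It remains to evaluate $\E f_k$. Let $M'$ be the number of rows with $k_\mu=0$, and let $a\equiv k/N^{1/2}$. The other rows contribute $\zeta\cdot\sigma-N\beta|a|^2/2$ to the exponent. Replace the entries of the $M'$ rows by gaussians, one at a time. Since $u',u'',u'''$ are bounded, the third derivative of $f_k$ in one such entry is $O_K(N^{-3/2})$. The total change in $\E f_k$ is thus $O_K(N^{1/2})$.

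Finally replace $u(x)$ by $\beta x^2/2$. This increases the expectation. By Jensen's inequality the increase is at most $\beta K^{-2}\E\la\sum_\mu x_\mu^4\ra$, where $x=G\sigma/N^{1/2}$ and $\la\cdot\ra$ is the Gibbs average for \eqref{e:FF}. Under $\E\la\cdot\ra$ the vector $x$ is rotationally invariant, and $|x|\le\|G\|$. Hence $\E\la\sum_\mu x_\mu^4\ra\le3\E\|G\|^4/M'\le CN$. Taking $K$ large proves the claim.
\end{proof}

\noindent In Sections~\ref{s:tap}--\ref{s:root} we work with \eqref{e:FF}. There $M/N\to\alpha>0$, and $a$ may depend on $N$ but has bounded norm.

\section{TAP iteration and conditional moments}\label{s:tap}

\noindent In this section the parameters are as in \eqref{e:params}. Let $\HH_\star\equiv\E[\log(2\cosh H)-H\tanh H]$ and
\begin{equation}\label{e:Ustar}
\UU_\star\equiv\frac{\beta m^2}2+\HH_\star+\frac{\rho}{2\beta}+\frac\alpha2\log\frac\kappa\beta.
\end{equation}

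\begin{ppn}\label{p:ball}
Under Condition~\ref{c:second}, if $1-2\delta<m$ then $\liminf_N\FF(B_\delta;M,0)\ge\UU_\star$.
\end{ppn}

\subsection{State evolution}
Let $X\equiv G/N^{1/2}$. Starting from $\bn^{(0)}=0\in\R^M$ and $\bmm^{(1)}=q^{1/2}\one\in\R^N$, define
\[\bn^{(s)}=\kappa\big(X\bmm^{(s)}-v\bn^{(s-1)}\big),\qquad
\bH^{(s+1)}=h\one+X^{\mathsf t}\bn^{(s)}-\alpha\kappa\bmm^{(s)},\qquad
\bmm^{(s+1)}=\tanh\bH^{(s+1)}.\]
The state evolution theorem \cite{BM11,Bol14} gives the following, with all limits in probability. The limits $q_{r,s}=\lim\bmm^{(r)}\cdot\bmm^{(s)}/N$ exist, and $\bn^{(r)}\cdot\bn^{(s)}/N\to\alpha\kappa^2q_{r,s}$. The joint empirical law of the coordinates of $\bH^{(r+1)}$ and $\bH^{(s+1)}$ converges, with second moments, to a gaussian law with means $h$ and covariances $\alpha\kappa^2q_{r,s}$.

Since $\alpha\kappa^2q=\rho$, we have $q_{s,s}=q$. Also $q_{1,2}=q^{1/2}m\in[0,q]$ and $q_{s+1,s+2}=\psi(q_{s,s+1})$. Here $\psi(c)\equiv\E\tanh H\tanh H'$, for jointly gaussian copies $H,H'$ with covariance $\alpha\kappa^2c$. On $[0,q]$ we have $\psi\ge0$, $\psi(q)=q$, and
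\[0\le\psi'\le\alpha\kappa^2\,\E\sech^4H\le\lambda\gamma<1,\]
because $\alpha\kappa^2\le\lambda$ and $\sech^2H\le(\tanh H)/H$. Therefore $q_{s,s+1}\to q$, so consecutive iterates become close.

Fix a large $\ell$ and write $\bmm\equiv\bmm^{(\ell+1)}$, $\bH\equiv\bH^{(\ell+1)}$, $\bn\equiv\bn^{(\ell)}$. Recall that $1/\kappa+v=1/\beta$. With high probability,
\begin{equation}\label{e:tap}
|\beta X\bmm-\bn|+|X^{\mathsf t}\bn-(\bH-h\one+\alpha\kappa\bmm)|\le\eta_\ell N^{1/2},
\end{equation}
where $\eta_\ell\to0$ as $\ell\to\infty$.

We condition on the $\sigma$-field $\GG$ generated by $X\bmm^{(s)}$ for $s\le\ell+1$ and $X^{\mathsf t}\bn^{(s)}$ for $s\le\ell$. Let $P$ project onto the orthogonal complement of these $\bmm^{(s)}$, and $P'$ onto that of these $\bn^{(s)}$. Each vector that we multiply by $X$ or $X^{\mathsf t}$ is determined by the earlier products. Hence, given $\GG$, the matrix $P'XP$ has the law of $P'\tilde XP$ for an independent copy $\tilde X$ of $X$. From now on we work on a $\GG$-measurable event of probability $1-o(1)$, on which \eqref{e:tap} holds and the empirical averages used below are within a deterministic $o(1)$ of their limits.

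\subsection{Restricted partition function}
Let $\pi$ be the product measure on the cube with mean $\bmm$, and write $x\equiv\sigma-\bmm$. Let $\mathbb{H}$ be the set of $\sigma$ such that
\begin{enumerate}[(i)]
\item the projection of $x$ onto the span of $\bmm^{(1)},\ldots,\bmm^{(\ell+1)},\bH$ has norm at most $N^{1/4}$; and
\item each of $|x|^2$ and $\sum_i(m_i/H_i)x_i^2$ is within $N^{3/4}$ of its mean under $\pi$.
\end{enumerate}
Chebyshev's inequality gives $\pi(\mathbb{H})\to1$. The span in (i) contains $\one$. So, uniformly on $\mathbb{H}$,
\begin{equation}\label{e:slice}
\bs=m+o(1),\quad\pi(\sigma)=e^{-N\HH_\star+o(N)},\quad\frac{|x|^2}N=v+o(1),\quad\frac1N\sum_i\frac{m_i}{H_i}x_i^2=\gamma+o(1).
\end{equation}
Let $\hat x\equiv(Nv)^{1/2}Px/|Px|$, so that $|\hat x-x|=o(N^{1/2})$ on $\mathbb{H}$. With $d$ the rank of $P'$, define
\[\mathbf{Z}\equiv(1-\beta v)^{d/2}\sum_{\sigma\in\mathbb{H}}\pi(\sigma)\exp\Big\{\frac\beta2|P'X\hat x|^2\Big\}.\]

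\begin{lem}\label{l:moments}
We have $\E(\mathbf{Z}\,|\,\GG)=1-o(1)$ and $\E(\mathbf{Z}^2\,|\,\GG)\le e^{o(N)}$.
\end{lem}

\begin{proof}
Given $\GG$, the vector $P'X\hat x$ is gaussian with covariance $vP'$. Since $1-\beta v=\beta/\kappa>0$, the first moment equals $\pi(\mathbb{H})$. For a pair $\sigma,\sigma'$ let $r\equiv\hat x\cdot\hat x'/N\in[-v,v]$. As $\kappa v<1$, a two-dimensional gaussian integral gives
\[\E(\mathbf{Z}^2\,|\,\GG)=\sum_{\sigma,\sigma'\in\mathbb{H}}\frac{\pi(\sigma)\pi(\sigma')}{(1-\kappa^2r^2)^{d/2}}
\le e^{o(N)}\sum_{\sigma'\in\mathbb{H}}\pi(\sigma')\sum_\sigma\pi(\sigma)\exp\Big\{\frac{\lambda(x\cdot x')^2}{2N}\Big\}.\]
The inequality uses $-\alpha\log(1-\kappa^2r^2)\le\lambda r^2$, which holds by convexity in $r^2$. The Kearns--Saul inequality \cite{KS98,BK13} states that for a spin of mean $m_i=\tanh H_i$,
\[\E_\pi e^{sx_i}\le\exp\Big\{\frac{s^2m_i}{2H_i}\Big\}\quad\text{for all }s\in\R.\]
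By \eqref{e:slice}, for fixed $\sigma'\in\mathbb{H}$ the variable $x\cdot x'/N^{1/2}$ is subgaussian under $\pi$, with variance proxy $\gamma+o(1)$. Writing $e^{\lambda w^2/2}=\E e^{\lambda^{1/2}wz}$, we see that the inner sum is at most $(1-\lambda\gamma-o(1))^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ball}]
By Lemma~\ref{l:moments} and the Paley--Zygmund inequality, $\P(\mathbf{Z}\ge1/2)\ge e^{-o(N)}$. This remains true if we also require $\|X\|\le C_0$. On that event, \eqref{e:tap} and (i) give for $\sigma\in\mathbb{H}$
\[\frac\beta2|X\sigma|^2=\frac\beta2|X\bmm|^2+\beta x\cdot X^{\mathsf t}X\bmm+\frac\beta2|Xx|^2
\ge\frac{N\rho}{2\beta}+\frac\beta2|P'X\hat x|^2-C\eta_\ell N-o(N),\]
with $C$ independent of $\ell$. By \eqref{e:slice} we have $\mathbb{H}\subseteq B_\delta$. Summing over $\mathbb{H}$, we find that the partition function in \eqref{e:FF} is at least $\exp\{N(\UU_\star-C\eta_\ell-o(1))\}$ with probability $e^{-o(N)}$. Lemma~\ref{l:conc} turns this into the same lower bound for $\FF(B_\delta;M,0)$. Now let $\ell\to\infty$.
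\end{proof}

\section{Linearization and overlap structure}\label{s:overlap}

\subsection{Linearization}
Let $\nu$ be the uniform probability measure on the unit sphere of $\R^M$. For $b\ge0$ and $h\in\R$ define
\begin{equation}\label{e:Lambda}
\Lambda_A(b,h)\equiv\frac1N\E\log\sum_{\sigma\in A}\int\exp\{b\,y\cdot G\sigma+Nh\bs+\zeta\cdot\sigma\}\,\nu(dy).
\end{equation}
The logarithm in \eqref{e:Lambda} has variance $O(N)$, by the gaussian Poincar\'e inequality in $G$ and the Efron--Stein inequality in the $\zeta_i$. The same holds for the variants used below. Let
\[I(b)\equiv\frac{b^2}{2\beta}-\frac\alpha2\Big(1+\log\frac{b^2}{\alpha\beta}\Big),\qquad
\KK(s)\equiv\max_{0\le c<1}\Big\{sc+\frac\alpha2\log(1-c^2)\Big\}.\]
Under $\nu$, one coordinate of $y$ has density proportional to $(1-c^2)^{(M-3)/2}$. Hence
\begin{equation}\label{e:spherical}
\frac1N\log\int e^{y\cdot w}\,\nu(dy)=\KK(|w|/N)+o(1),\quad\text{uniformly over }|w|\le CN.
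\end{equation}

\begin{lem}\label{l:linear}
Uniformly over nonempty $A$,
\[\FF(A;M,a)=\max_{b>0,\,h\in\R}\Big\{\Lambda_A(b,h)-I(b)-\frac{h^2}{2\beta}\Big\}+o(1),\]
and the maximizers lie in a fixed compact subset of $(0,\infty)\times\R$.
\end{lem}

\begin{proof}
Compactness follows from $|\Lambda_A(b,h)-\Lambda_A(0,0)|\le Cb+|h|$. Optimizing separately over $bc$ and $b^2(1-c^2)$ gives $\max_b\{\KK(bg)-I(b)\}=\beta g^2/2$ for $g\ge0$, attained at $b^2=\alpha\beta+\beta^2g^2$. Also $\max_h\{h\bs-h^2/(2\beta)\}=\beta\bs^2/2$. Apply these identities to each $\sigma$, with $g=|G\sigma|/N$, and use \eqref{e:spherical}. For $G\in D$ we may restrict $(b,h)$ to a fixed finite net, at an arbitrarily small cost. The sum over $\sigma$ of a finite maximum is within a constant factor of the maximum of the sums. The variance bound then allows us to exchange the maximum with the expectation.
\end{proof}

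\subsection{Ghirlanda--Guerra identities}
For replicas $(\sigma^i,y^i)$ write
\[R_{ij}\equiv\frac{\sigma^i\cdot\sigma^j}N,\qquad Q_{ij}\equiv y^i\cdot y^j,\qquad O_{ij}\equiv\frac{R_{ij}+Q_{ij}}2.\]
Enumerate the triples $(w_j,w'_j,p_j)$ with $w_j,w_j'\ge0$ rational, $w_j+w_j'\le1$, and $p_j\ge1$ an integer. Let $g_j(\sigma,y)$ be independent centered gaussian fields with covariance $(w_jR_{12}+w'_jQ_{12})^{p_j}$. For $\mathbf{x}\in[1,2]^{\mathbb N}$, the \emph{perturbation} is
\[\mathfrak{h}(\sigma,y)\equiv N^{1/3}\sum_{j\ge1}\frac{x_j}{2^jp_j}\,g_j(\sigma,y).\]
Adding $\mathfrak{h}$ to a Hamiltonian changes $\E\log Z$ by $O(N^{2/3})$. Write $\E_{\mathbf{x}}$ for the average over i.i.d.\ uniform $x_j$. An array $(R,Q)$ satisfies the \emph{Ghirlanda--Guerra identities} if
\begin{equation}\label{e:gg}
\E[f\,\phi(R_{1,n+1},Q_{1,n+1})]=\frac1n\E f\;\E\phi(R_{12},Q_{12})+\frac1n\sum_{i=2}^n\E[f\,\phi(R_{1i},Q_{1i})]
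\end{equation}
for all $n\ge2$, all bounded measurable $\phi$, and all bounded measurable functions $f$ of the overlaps of the first $n$ replicas. The next lemma is standard \cite[Theorems 2 and 3]{Pan15}. We recall the proof because our state space is different.

\begin{lem}\label{l:gg}
Consider a sequence of perturbed Gibbs measures with $\Var\log Z=O(N)$. For polynomial $f$ and $\phi$, the error in \eqref{e:gg} under $\E\la\cdot\ra$ tends to zero in $L^1(\E_{\mathbf{x}})$.
\end{lem}

\begin{proof}
Fix $j$ and let $s\in[L,2L]$ be the coefficient of $g_j$, so $L\asymp N^{1/3}$. The function $\psi(s)=\log Z$ is convex, with $\psi'=\la g_j\ra$ and $\psi''=\la(g_j-\la g_j\ra)^2\ra$. Integration by parts gives $0\le\E\psi'(s)\le2s$. Hence the average of $\E\psi''$ over $s$ is at most $4$. With $d=N^{1/4}$, convexity gives
\[\E|\psi'(s)-\E\psi'(s)|\le\E\psi'(s+d)-\E\psi'(s-d)+CN^{1/2}/d,\]
and the average of the right side over $s$ is $O(N^{1/4})$. So $\E_{\mathbf{x}}\E\la|g_j-\E\la g_j\ra|\ra=o(L)$. Integrating by parts in $\E\la fg_j(\sigma^1,y^1)\ra$ yields the claim for $\phi=(w_jR+w_j'Q)^{p_j}$. These functions and the constants span all polynomials.
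\end{proof}

\noindent We use the following results of Panchenko; see \cite[Theorem 4]{Pan15} and \cite[Section 2.4]{Pan13}.

\begin{thm}[Panchenko]\label{t:pan}
Let $(R,Q)$ be a pair of nonnegative definite arrays with unit diagonals, whose joint law is invariant under permutations of the replicas and satisfies \eqref{e:gg}.
\begin{enumerate}[a.]
\item There are nondecreasing Lipschitz maps $L_1,L_2:[0,1]\to[0,1]$ such that, almost surely, $O_{12}\ge0$, $R_{12}=L_1(O_{12})$ and $Q_{12}=L_2(O_{12})$.
\item Almost surely $O_{12}\ge\min\{O_{13},O_{23}\}$.
\item If finitely supported laws on $[0,1]$ converge to the law of $O_{12}$, then the off-diagonal overlap arrays of the corresponding Ruelle probability cascades converge in law to $(O_{ij})_{i\ne j}$.
\end{enumerate}
\end{thm}

\section{Free energy of a Hamming sphere}\label{s:sphere}

\noindent In this section $\beta\ge1$ and $\beta<\kappa\le2\beta$, and we put $v\equiv1/\beta-1/\kappa$. For $m'\in(0,1)$ and $\rho'\ge0$ let
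\begin{align}
\HH_{m'}(\rho')&\equiv\min_{h'\in\R}\big\{\E\log\big(2\cosh(h'+(\rho')^{1/2}z)\big)-h'm'\big\},\qquad
J(\kappa)\equiv\frac\alpha2\Big(\kappa-\frac\kappa\beta+1+\log\frac\kappa\beta\Big),\notag\\
\UU(m')&\equiv\frac{\beta(m')^2}2+J(\kappa)+\sup_{\rho'\ge0}\Big\{\HH_{m'}(\rho')-\frac{\rho'v}2\Big\}.\label{e:U}
\end{align}

\begin{ppn}\label{p:sphere}
We have $\FF(S_\delta;M,a)-\beta|a|^2/2\le\UU(1-2\delta)+o(1)$, uniformly over $|a|\le C_0$.
\end{ppn}

\noindent We first prove an interpolation bound. Let $\mathbf{z}\in\R^N$ and $\mathbf{g}\in\R^M$ be standard gaussian vectors, independent of everything else.

\begin{lem}\label{l:interp}
For $b>0$ and $p\in[0,1)$,
\[\Lambda_A(b,0)\le\frac1N\E\log\sum_{\sigma\in A}e^{(bp^{1/2}\mathbf{z}+\zeta)\cdot\sigma}+\frac{b^2(1-p)}2+\frac\alpha2\Big(\frac p{1-p}+\log(1-p)\Big)+o(1).\]
\end{lem}

\begin{proof}
For $r\in[0,1]$ and $s\ge0$, let $\Psi_{\mathbf{x}}(r,s)$ be $N^{-1}\E\log Z$ for the Hamiltonian
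\[br^{1/2}y\cdot G\sigma+b((1-r)p)^{1/2}\mathbf{z}\cdot\sigma+sN^{1/2}\mathbf{g}\cdot y+\zeta\cdot\sigma+\mathfrak{h}(\sigma,y).\]
Let $\Psi\equiv\E_{\mathbf{x}}\Psi_{\mathbf{x}}$. Gaussian integration by parts gives
\[\partial_r\Psi_{\mathbf{x}}=\frac{b^2(1-p)}2-\frac{b^2}2\E\la R_{12}(Q_{12}-p)\ra,\qquad\partial_s\Psi_{\mathbf{x}}=s(1-\E\la Q_{12}\ra).\]
Fix $\eps>0$ and let $V(r)\equiv\max_{s\ge\eps}\{\Psi(r,s)-(1-p)s^2/2\}$. Since $\partial_s\Psi\le\E|\mathbf{g}|/N^{1/2}$, the maximum is attained at a bounded $s_r$. Each $\Psi_{\mathbf{x}}$ is convex in $s$ and within $O(N^{-1/3})$ of $\Psi$. Comparing $s_r$ with $s_r+N^{-1/6}$ gives $\partial_s\Psi_{\mathbf{x}}(r,s_r)\le(1-p)s_r+O(N^{-1/6})$. Thus at $(r,s_r)$ we have $\E\la Q_{12}\ra\ge p-o(1)$, uniformly in $r$ and $\mathbf{x}$.

At the same points we claim that, uniformly in $r$,
\[\E_{\mathbf{x}}\big[\E\la R_{12}Q_{12}\ra-\E\la R_{12}\ra\E\la Q_{12}\ra\big]\ge-o(1).\]
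Otherwise Lemma~\ref{l:gg} provides a sequence of $(r,\mathbf{x})$ along which the overlaps converge to an array that satisfies \eqref{e:gg} and has $R_{12},Q_{12}$ negatively correlated. This contradicts Theorem~\ref{t:pan}a.

Since $\la R_{12}\ra=|\la\sigma\ra|^2/N\ge0$, it follows that $\partial_r\Psi(r,s_r)\le b^2(1-p)/2+o(1)$. The function $V$ is Lipschitz, with $V'(r)=\partial_r\Psi(r,s_r)$ almost everywhere. Therefore
\[\Psi(1,0)\le\Psi(1,\eps)\le V(1)+\eps^2\le V(0)+\frac{b^2(1-p)}2+\eps^2+o(1).\]
At $r=0$ we may drop $\mathfrak{h}$, and then $\sigma$ and $y$ decouple. By \eqref{e:spherical}, the contribution of $y$ to $V(0)$ is at most $o(1)$ plus
\[\sup_{s\ge0}\Big\{\KK(s\alpha^{1/2})-\frac{(1-p)s^2}2\Big\}=\frac\alpha2\max_c\Big\{\frac{c^2}{1-p}+\log(1-c^2)\Big\}.\]
The maximum is at $c^2=p$. Let $\eps\downarrow0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sphere}]
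Let $m'=1-2\delta$. By passing to a subsequence we may assume that $|a|$ converges, and that the maximizer in Lemma~\ref{l:linear} does too. Since $\bs=m'+o(1)$ on $S_\delta$, there is then a fixed $b>0$ with
\[\FF(S_\delta;M,a)=\frac{\beta(m')^2}2+\Lambda_{S_\delta}(b,0)-I(b)+o(1).\]
Let $\kappa'\equiv\min\{\kappa,b^2/\alpha\}$ and $\rho'\equiv b^2-\alpha\kappa'$. Lemma~\ref{l:interp} with $p=\rho'/b^2$ gives, for every $h'$,
\[\Lambda_{S_\delta}(b,0)-I(b)\le\E\log\big(2\cosh(h'+(\rho')^{1/2}z+\zeta_1)\big)-h'm'+J(\kappa')-\frac{\rho'}2\Big(\frac1\beta-\frac1{\kappa'}\Big)+o(1).\]
If $\kappa'<\kappa$ then $\rho'=0$, and $J$ is increasing because $\beta\ge1$. So we may replace $\kappa'$ by $\kappa$ on the right.

A random sign can be written as $\E[(\pi/2)^{1/2}z'\,|\,\sgn z']$ with $z'$ standard gaussian. By Jensen's inequality we may therefore replace $\zeta_1$ by a centered gaussian of variance $\rho''\equiv\pi\beta^2|a|^2/2$. Optimizing over $h'$ gives
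\[\Lambda_{S_\delta}(b,0)-I(b)-\frac{\beta|a|^2}2\le J(\kappa)+\HH_{m'}(\rho'+\rho'')-\frac{(\rho'+\rho'')v}2+\frac{\beta|a|^2}2\Big(\frac{\pi\beta v}2-1\Big)+o(1).\]
The last bracket is negative because $\beta v\le1/2$.
\end{proof}

\section{TAP equations at the root state}\label{s:root}

\noindent We now show that any barrier forces a solution of the fixed point equations \eqref{e:params}, with a general nonlinearity in place of $\tanh$. In this section $\beta$ is arbitrary, and $m,q,\rho,\kappa,h$ are no longer given by \eqref{e:params}.

\begin{ppn}\label{p:root}
Suppose that $\FF(B_\delta;M,a)-\FF(S_\delta;M,a)\ge c>0$ along a subsequence. Then there are $m,q,\rho,\kappa>0$ and a function $\theta\in\Theta$ with bounded continuous derivative such that, for $H=\beta m+\rho^{1/2}z$,
\begin{equation}\label{e:root}
m=\E\theta(H),\qquad q\ge\E\theta(H)^2,\qquad\frac1\beta=\E\theta'(H)+\frac1\kappa,\qquad\rho=\alpha\kappa^2q.
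\end{equation}
Consequently $\alpha\le\amon$.
\end{ppn}

\noindent We pass to further subsequences without comment. Let $(b_N,h_N)$ be a maximizer in Lemma~\ref{l:linear} for $A=B_\delta$. We may assume that $(b_N,h_N)\to(b,h)$ with $b>0$, and that $\zeta_1$ converges in law. Put $m\equiv h/\beta$. Let $\la\cdot\ra$ be the Gibbs average, over $\sigma\in B_\delta$ and $y$ in the unit sphere, for the Hamiltonian
\begin{equation}\label{e:ham}
b_N\,y\cdot G\sigma+Nh_N\bs+\zeta\cdot\sigma+\mathfrak{h}(\sigma,y).
\end{equation}
By Lemma~\ref{l:gg} we can choose $\mathbf{x}$, depending on $N$, so that the overlaps converge in law to an array satisfying \eqref{e:gg}. Expectations of overlaps without brackets refer to this limit. Let $o_\star$ be the smallest point of the support of $O_{12}$, and define
\[q\equiv L_1(o_\star),\qquad p\equiv L_2(o_\star),\qquad\rho\equiv b^2p,\qquad\bar R\equiv\E R_{12},\qquad\bar Q\equiv\E Q_{12}.\]

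\subsection{Concentration estimates}
Write $E_{ij}\equiv y^i\cdot G\sigma^j/N$.

\begin{lem}\label{l:typical}
We have $\E\la\one\{\sigma\in S_\delta\}\ra\to0$. In probability under $\E\la\cdot\ra$,
\[\bs\to m,\qquad E_{11}\to\frac b\beta-\frac\alpha b,\qquad E_{12}-\frac b\beta Q_{12}\to0.\]
In particular $m\ge1-2\delta>0$.
\end{lem}

\begin{proof}
Let $\la\cdot\ra_0$ be the Gibbs average without $\mathfrak{h}$. It suffices to show that, with high probability, each exceptional event is exponentially small under $\la\cdot\ra_0$. Indeed, $\mathfrak{h}$ has variance $O(N^{2/3})$. With high probability it increases the unnormalized weight of such an event by at most $e^{o(N)}$, by Markov's inequality, and decreases the partition function by at most $e^{o(N)}$, by Jensen's inequality.

The hypothesis and Lemma~\ref{l:linear} give $\Lambda_{S_\delta}(b_N,h_N)\le\Lambda_{B_\delta}(b_N,h_N)-c+o(1)$. With the variance bound, this proves the first claim. By maximality, for small $s$ and $s'$,
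\[\Lambda_{B_\delta}(b_N+s,h_N+s')-\Lambda_{B_\delta}(b_N,h_N)\le sI'(b_N)+\frac{s'h_N}\beta+C(s^2+(s')^2).\]
With high probability the left side equals $N^{-1}\log\la\exp\{N(sE_{11}+s'\bs)\}\ra_0+o(1)$. Chernoff's bound then gives the limits of $\bs$ and $E_{11}$, since $I'(b)=b/\beta-\alpha/b$.

For the last claim, fix $\sigma^2$ and $y^1$, and let $\mathbf{e}\equiv G\sigma^2/|G\sigma^2|$. Under $\la\cdot\ra_0$, the variable $y^2\cdot\mathbf{e}$ has density proportional to $(1-c^2)^{(M-3)/2}\exp\{b_N|G\sigma^2|c\}$. The log-density has second derivative at most $3-M$. So $y^2\cdot\mathbf{e}$ concentrates exponentially around the mode $c_\star$, which solves
\[(M-3)c_\star=b_N|G\sigma^2|(1-c_\star^2).\]
The component of $y^2$ orthogonal to $\mathbf{e}$ has a uniform direction. Thus, up to arbitrarily small errors and outside an exponentially small event,
\[bE_{22}\approx\frac{\alpha c_\star^2}{1-c_\star^2},\qquad Q_{12}\approx c_\star\,y^1\cdot\mathbf{e}\approx\frac{b(1-c_\star^2)}\alpha E_{12}.\]
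The first relation and the limit of $E_{22}$ give $1-c_\star^2\approx\alpha\beta/b^2$. The second then gives the claim.
\end{proof}

\subsection{Equations for the patterns}

\begin{lem}\label{l:patterns}
There is $\kappa>0$ with $1/\beta=1-\bar R+1/\kappa$ and $\rho=\alpha\kappa^2q$.
\end{lem}

\begin{proof}
Let $f=f(O_{12})$ be continuous. Gaussian integration by parts in $G$ gives
\[\E\la E_{11}\ra=b_N\E\la1-R_{12}Q_{12}\ra,\qquad\E\la fE_{12}\ra=b_N\E\la f\,(R_{12}+Q_{12}-2Q_{13}R_{23})\ra.\]
Since $|E_{ij}|\le\|G\|/N^{1/2}$, we may pass to the limit using Lemma~\ref{l:typical}:
\begin{equation}\label{e:ibp}
\frac1\beta-\frac\alpha{b^2}=1-\E[R_{12}Q_{12}],\qquad\frac{\E[fQ_{12}]}\beta=\E[f\,(R_{12}+Q_{12}-2Q_{13}R_{23})].
\end{equation}
First take $f=1$. By \eqref{e:gg} we have $2\E[Q_{13}R_{23}]=\bar Q\bar R+\E[R_{12}Q_{12}]$. Subtracting the two equations in \eqref{e:ibp} gives
\[b^2(1-\bar Q)\Big(\frac1\beta-(1-\bar R)\Big)=\alpha.\]
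So $\kappa\equiv b^2(1-\bar Q)/\alpha$ is positive and satisfies the first claim.

Next take a continuous $f_\eps\ge0$ that vanishes above $o_\star+\eps$ and has $\E f_\eps(O_{12})=1$. Where $f_\eps(O_{12})>0$, Theorem~\ref{t:pan}b shows that $O_{13}$ or $O_{23}$ lies in $[o_\star,o_\star+\eps]$. Hence $(Q_{13}-p)(R_{23}-q)=O(\eps)$ there. By \eqref{e:gg},
\[2\E[f_\eps R_{23}]=\bar R+q+O(\eps),\qquad2\E[f_\eps Q_{13}]=\bar Q+p+O(\eps).\]
Together these give $2\E[f_\eps Q_{13}R_{23}]=p\bar R+q\bar Q+O(\eps)$. Letting $\eps\downarrow0$ in \eqref{e:ibp}, we obtain $p/\beta=p(1-\bar R)+q(1-\bar Q)$. That is, $p/\kappa=\alpha\kappa q/b^2$.
\end{proof}

\subsection{Equations for the spins}
Let $\mathbf{g}\in\R^M$ be a new standard gaussian column, and $\zeta_0$ an independent copy of $\zeta_1$. The cavity field of replica $i$ is
\[W^i\equiv h_N+\zeta_0+b_N\,\mathbf{g}\cdot y^i.\]
Conditionally on everything else, it has bounded exponential moments of every order.

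\begin{lem}\label{l:cavity}
For continuous $f=f(O_{12})$,
\begin{equation}\label{e:cavity}
\E\frac{\la\sinh W^1\ra}{\la\cosh W^1\ra}\to m,\qquad
\E\frac{\la f\sinh W^1\sinh W^2\ra}{\la\cosh W^1\ra^2}-\E\frac{\la fR_{12}\cosh W^1\cosh W^2\ra}{\la\cosh W^1\ra^2}\to0.
\end{equation}
\end{lem}

\begin{proof}
Adjoin a free spin $\sigma_0$, add $\sigma_0W$ to \eqref{e:ham}, and call the resulting average $\la\cdot\ra_+$. Its $(\sigma,y)$-marginal has density at most $\cosh W$ with respect to $\la\cdot\ra$. So Lemma~\ref{l:typical} also holds for $\la\cdot\ra_+$.

We make two changes. First, remove the configurations with $\sigma\in S_\delta$ and $\sigma_0=-1$, which have vanishing mass. What remains is the set of configurations of $N+1$ spins with at most $\lfloor\delta N\rfloor$ minus signs. Second, use the overlap of all $N+1$ spins in the covariance of $\mathfrak{h}$. This changes the covariance by $O(N^{-1/3})$ uniformly. By gaussian interpolation, it changes the expected Gibbs average of a bounded function of two replicas by $O(N^{-1/3})$.

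After these changes the law of the system is symmetric in the $N+1$ spins. Hence $\E\la\sigma_0-\bs\ra_+\to0$ and $\E\la f\,(\sigma_0^1\sigma_0^2-R_{12})\ra_+\to0$. Summing over $\sigma_0$ gives \eqref{e:cavity}.
\end{proof}

\noindent We shall evaluate \eqref{e:cavity} on Ruelle cascades, using their invariance under reweighting; see \cite{BS98}, \cite[Section 4.2]{Pan13} or \cite[Section 14.3]{Tal11}. The statement is as follows. Attach independent gaussian increments to the edges of a cascade, with variance depending only on the level. Let $Y$ be the sum of the increments along the path to a leaf. Fix $x\in\R$, multiply the weight of each leaf by $\cosh(x+Y)$, normalize, and sample two leaves. On average over the cascade and the increments:
\begin{enumerate}[(i)]
\item the level $k$ at which the two paths split has the same law as before reweighting; and
\item given $k$, the increments along the two paths are two copies of a process whose law does not depend on $k$, which agree up to level $k$ and are conditionally independent afterwards.
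\end{enumerate}
Let $\la\cdot\ra_{\mathrm{c}}$ be the average over the cascade, and define
\[T(x)\equiv\frac{\la\sinh(x+Y)\ra_{\mathrm{c}}}{\la\cosh(x+Y)\ra_{\mathrm{c}}},\qquad\theta_{\mathrm{c}}(x)\equiv\E T(x).\]
By (ii), the mean of $\tanh(x+Y^1)\tanh(x+Y^2)$ given $k$ is the second moment of a conditional expectation of $\tanh(x+Y^1)$. It is therefore at least $\theta_{\mathrm{c}}(x)^2$. With (i), this gives for $f=f(O_{12})\ge0$
\begin{equation}\label{e:cascade}
\E\frac{\la f\cosh(x+Y^1)\cosh(x+Y^2)\ra_{\mathrm{c}}}{\la\cosh(x+Y)\ra_{\mathrm{c}}^2}=\E\la f\ra_{\mathrm{c}},\qquad
\E\frac{\la f\sinh(x+Y^1)\sinh(x+Y^2)\ra_{\mathrm{c}}}{\la\cosh(x+Y)\ra_{\mathrm{c}}^2}\ge\theta_{\mathrm{c}}(x)^2\,\E\la f\ra_{\mathrm{c}}.
\end{equation}
By Jensen's inequality, \eqref{e:cascade} remains true if $Y$ also includes an independent symmetric variable common to all leaves. Since $Y$ is symmetric in law, $\theta_{\mathrm{c}}$ is odd. Since $T'=1-T^2$, we have
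\begin{equation}\label{e:thetaprime}
|\theta_{\mathrm{c}}|\le1,\qquad\theta_{\mathrm{c}}'=1-\E T^2\in[0,1],\qquad|\theta_{\mathrm{c}}''|\le2.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:root}]
In each expectation in \eqref{e:cavity}, replace $\la\cosh W^1\ra$ by its empirical average over $n$ further replicas. Since $\cosh\ge1$, the error is $O(n^{-1/2})$, uniformly in $N$. After integrating out $\mathbf{g}$ and $\zeta_0$, what remains is the mean of a continuous function of finitely many overlaps. The same approximation applies to cascades. By Theorem~\ref{t:pan}c, the limits in \eqref{e:cavity} can thus be computed along a sequence of cascades with overlap values in $[o_\star,1]$, taking $R=L_1(O)$ and $Q=L_2(O)$ off the diagonal.

On such a cascade all the covariances $b^2Q_{ij}$ are at least $\rho$. So we can write
\[W^i=H+Y^i+\tilde Y^i,\qquad H=h+\rho^{1/2}z.\]
Here $z$ is shared by all replicas. The term $Y^i$ is the limit of $\zeta_0$ plus a gaussian field on the tree with covariance $b^2L_2(O)-\rho$. The $\tilde Y^i$ are centered gaussians, independent across replicas, which supply the rest of the variance. Averaging over $\tilde Y^i$ multiplies $\sinh$ and $\cosh$ by the same constant, so these terms cancel from \eqref{e:cavity}.

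Now condition on $H$ and apply \eqref{e:cascade} with $x=H$. By \eqref{e:thetaprime} and the Arzel\`a--Ascoli theorem, we may assume that $\theta_{\mathrm{c}}\to\theta$ and $\theta_{\mathrm{c}}'\to\theta'$ locally uniformly, with $\theta$ odd and nondecreasing. The first limit in \eqref{e:cavity} gives $\E\theta(H)=m>0$, so $\theta\in\Theta$. The second, with $f=1$, gives $1-\E\theta'(H)=\bar R$. With $f=f_\eps$ as in Lemma~\ref{l:patterns}, it gives
\[\E\theta(H)^2\le\E[f_\eps R_{12}]=q+O(\eps).\]
Together with Lemma~\ref{l:patterns}, this proves \eqref{e:root}. In particular $q\ge m^2>0$, and so $\rho>0$.

Finally let $t\equiv\beta m/\rho^{1/2}$ and $\vartheta(x)\equiv\theta(\rho^{1/2}x)$, so that $\theta(H)=\vartheta(t+z)$. By \eqref{e:root} and gaussian integration by parts,
\[\big(\alpha\E\vartheta(t+z)^2\big)^{1/2}\le(\alpha q)^{1/2}=\frac{\rho^{1/2}}\kappa=\frac mt-\rho^{1/2}\E\theta'(H)=\E[(t^{-1}-z)\vartheta(t+z)].\]
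Thus $\alpha\le\sA(t,\vartheta)\le\amon$.
\end{proof}

\section{Conclusion}\label{s:conclusion}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
First let $\beta<\infty$, and take $0<\eps<\alpha-\amon$. We claim that
\[\FF(B_\delta;M',a)-\FF(S_\delta;M',a)\to0\quad\text{uniformly over }(M',a)\in\mathcal{A}_N.\]
Otherwise the hypothesis of Proposition~\ref{p:root} holds along a subsequence with $M'/N\to\alpha'\ge\alpha-\eps>\amon$, which is a contradiction. Proposition~\ref{p:transfer} now gives $\beta\Delta^1_{\beta,\delta}\le2\eps+o(1)$ with probability at least $1-2e^{-cN}$. Take a union bound over the patterns and let $\eps\downarrow0$.

For zero temperature, note that $0\le F_\beta-F_\infty\le(\log2)/\beta$. Hence $\Delta^\mu_{\infty,\delta}\le\Delta^\mu_{\beta,\delta}+(\log2)/\beta$ for every finite $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
We return to the parameters \eqref{e:params}. Since $\E[z\theta_\tau(t+z)]=\rho^{1/2}v$, the assumption $\alpha<\sA(t,\theta_\tau)$ reads $m/t-\rho^{1/2}v>(\alpha q)^{1/2}$. This is equivalent to $\beta m>h$. Also $m\le h$, because $h\mapsto\E\tanh(h+\rho^{1/2}z)$ is odd and $1$-Lipschitz. Hence $\beta>1$. Moreover $\kappa/\beta=1+\kappa v\in(1,2)$, so Proposition~\ref{p:sphere} applies.

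We claim that $\UU(m)=\UU_\star$ and $\UU'(m)=\beta m-h$. Let $h(s)$ be the minimizer defining $\HH_m(s^2)$, and $H_s\equiv h(s)+sz$. Then $\E\tanh H_s=m$ and $\HH_m'(s^2)=(1-\E\tanh^2H_s)/2$. Differentiating the first identity gives $\E[(h'(s)+z)\sech^2H_s]=0$. Therefore
\[\frac{d}{ds}\E\tanh^2H_s=2\,\E[(h'(s)+z)\tanh H_s\sech^2H_s]>0,\]
since this is a positive multiple of the covariance of two increasing functions of $z$, under the weight $\sech^2H_s$. So $\HH_m$ is strictly concave, and $\HH_m'(\rho)=v/2$. At $m'=m$ the supremum in \eqref{e:U} is thus attained only at $\rho'=\rho$, where the minimizing field is $h$. Now
\[\HH_m(\rho)=\HH_\star+\rho v,\qquad\alpha\Big(\kappa-\frac\kappa\beta+1\Big)=\alpha\kappa q=\frac\rho\beta-\rho v.\]
Substituting into \eqref{e:U} and comparing with \eqref{e:Ustar} gives $\UU(m)=\UU_\star$. Since $0\le\HH_{m'}(\rho')\le\log2+(\rho')^{1/2}$, the supremum may be restricted to a fixed compact interval. The envelope theorem then gives $\UU'(m)=\beta m-h>0$.

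Choose $\delta$ with $1-2\delta$ slightly smaller than $m$, so that $4\eps\equiv\UU_\star-\UU(1-2\delta)>0$. Note that $\FF(S_\delta;M',a)$ is nondecreasing in $M'$. By Propositions~\ref{p:transfer}, \ref{p:ball} and~\ref{p:sphere}, with probability at least $1-2e^{-cN}$,
\[\beta F_\beta(B_\delta)\ge\UU_\star-\eps-o(1),\qquad\beta F_\beta(S_\delta)\le\UU_\star-3\eps+o(1).\]
A union bound over the patterns completes the proof.
\end{proof}

\section{Quantitative estimates of the thresholds}\label{s:numbers}

\noindent It remains to prove Proposition~\ref{p:numbers}. We use $\varphi(3/4)<0.3012$, $0.241<\varphi(1)<0.242$, and the following rounded values.
\[\begin{array}{c|cccc}
t&1.7&2&2.1&2.14\\\hline
\varphi(t)&0.09404908&0.05399097&0.04398360&0.04040755\\
\Phi(t)&0.95543454&0.97724987&0.98213558&0.98382262
\end{array}\]
Let
\[s(t)\equiv\sA(t,\sgn)^{1/2}=\frac{2\Phi(t)-1}t-2\varphi(t)=\frac1t\int_{-t}^tx^2\varphi(x)\,dx.\]
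Since $|x|\varphi(x)\le\varphi(1)$, we have $s(t)\le0.242\,t$. Next, $s'=2t\varphi-s/t$ and $(t^2s')'=2t^2(2-t^2)\varphi$. So $t^2s'$ increases from zero until $t=2^{1/2}$, and decreases afterwards. The table gives $s'(2.1)>0$ and $-0.000587<s'(2.14)<0$. Hence $s$ increases on $(0,2.1]$, decreases on $[2.14,\infty)$, and has $s'\ge-0.00061$ in between. Since $s(2.14)\doteq0.3713556$, we conclude that
\begin{equation}\label{e:smax}
\max_ts(t)\le0.37138,\qquad\aags\le0.137924.
\end{equation}

\subsection{Bound for monotone responses}

\begin{lem}\label{l:amon}
We have $\sA(t,\theta)\le0.13829$ for all $t>0$ and $\theta\in\Theta$.
\end{lem}

\begin{proof}
Let $X\equiv|t+z|$, which has density $2\varphi(t)e^{-x^2/2}\cosh(tx)$ on $[0,\infty)$. Since $\E[\sgn(t+z)\,|\,X]=\tanh(tX)$,
\[\E[(t^{-1}-z)\theta(t+z)]=\E[k(X)\theta(X)],\qquad k(x)\equiv(t+t^{-1})\tanh(tx)-x.\]
In particular $\E k(X)=s(t)>0$. The function $k$ is concave on $[0,\infty)$, with $k(0)=0$, and is maximized at $x_\star=\arsinh(t)/t$. So there is a unique $c_0\in(0,x_\star)$ with $\E k(X\wedge c_0)=s(t)$.

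The difference $k(x)-k(x\wedge c_0)$ has mean zero at $x=X$. It is nonnegative to the left of some point and nonpositive to the right. As $\theta$ is nondecreasing, it follows that $\E[k(X)\theta(X)]\le\E[k(X\wedge c_0)\theta(X)]$. The Cauchy--Schwarz inequality gives
\[\sA(t,\theta)\le\E[k(X\wedge c_0)^2].\]
The value $k(x_\star)=(1+t^2)^{1/2}-\arsinh(t)/t$ increases with $t$, and is less than $0.33$ at $t=3/4$. This settles the case $t\le3/4$.

Now let $t\ge3/4$, and put $e(c)\equiv2\varphi(t)\,c\cosh(tc)$. For $c\le x_\star$, concavity gives $0\le k(c)-k(x\wedge c)\le k(c)(1-x/c)_+$. The density of $X$ is at most $e(c)/c$ on $[0,c]$. Therefore
\begin{equation}\label{e:trunc}
\E k(X\wedge c)\ge k(c)\Big(1-\frac{e(c)}2\Big),\qquad\Var k(X\wedge c)\le\frac{k(c)^2e(c)}3.
\end{equation}
From $\tanh y\ge y-y^3/3$ we also have
\begin{equation}\label{e:klower}
k(x)\ge t^2x\Big(1-\frac{(1+t^{-2})(tx)^2}3\Big).
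\end{equation}
Take $c=1/(3t)<x_\star$. Then $k(c)\ge0.299\,t$ and $e(c)\le0.705\,\varphi(t)/t\le0.284$, so $\E k(X\wedge c)\ge0.256\,t>s(t)$. Hence $tc_0\le1/3$, and $e_0\equiv e(c_0)$ is at most $0.705\,\varphi(t)/t$.

For $t\ge2$ we improve this bound. Here $e_0\le0.0191$, so \eqref{e:smax} and \eqref{e:trunc} give $k(c_0)\le0.375$. By \eqref{e:klower} we have $k(c_0)\ge0.953\,t^2c_0$, so $tc_0\le0.2$. Using \eqref{e:klower} again gives $k(c_0)\ge0.983\,t^2c_0$. Hence $e_0\le0.78\,\varphi(t)/t^2$ for $t\ge2$.

Finally, \eqref{e:trunc} at $c=c_0$ gives
\[\sA(t,\theta)\le s(t)^2\Big(1+\frac{e_0}{3(1-e_0/2)^2}\Big).\]
On each interval below we bound $e_0$ at the left endpoint, and bound $s$ at the right endpoint or by \eqref{e:smax}.
\[\begin{array}{c|ccc}
t&s(t)^2\le&e_0\le&\sA(t,\theta)\le\\\hline
{[0.75,1.7]}&0.121&0.284&0.1366\\
{[1.7,2]}&0.13636&0.0391&0.13821\\
{[2,2.1]}&0.137797&0.0106&0.13829\\
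{[2.1,\infty)}&0.137924&0.0078&0.13829
\end{array}\]
This proves the lemma.
\end{proof}

\subsection{Verification of the second moment condition}
Fix $\tau=0.075$. The quantities $m,q,\gamma$ and $w\equiv v/\tau$ depend only on $t$. Let $L$ have density $\frac12\sech^2$, so that $\E L^2=\pi^2/12$ and $\E L^4=7\pi^4/240$. Then
\[m=2\E\Phi(t+\tau L)-1,\qquad w=2\E\varphi(t+\tau L),\qquad\sA(t,\theta_\tau)=\frac{(m/t-w)_+^2}{1-\tau w}.\]

\begin{lem}\label{l:point}
We have $\sA(2.14,\theta_\tau)>0.1381$. For all $t\ge2.14$,
\[m>0.96,\qquad q\ge0.9938,\qquad0<\frac w{m/t-w}\le0.2201,\qquad\gamma\le0.0713\,\tau.\]
\end{lem}

\begin{proof}
First let $t=2.14$. For smooth $f$, Taylor's theorem gives
\[\Big|\E f(t+\tau L)-f(t)-\frac{\pi^2\tau^2}{24}f''(t)\Big|\le3.75\cdot10^{-6}\sup|f^{(4)}|.\]
We have $\sup|\varphi'''|\le0.56$ and $\sup|\varphi^{(4)}|\le1.2$. Take $f=2\varphi$, for which $f''(t)=2(t^2-1)\varphi(t)$. Then take $f=(2\Phi-1)/2.14-2\varphi$, for which $f''(t)=-2t^2\varphi(t)$. We obtain
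\[0.08147\le w\le0.0815,\qquad m/t-w\ge0.370488.\]
Hence $\sA(2.14,\theta_\tau)\ge0.370488^2/0.99389>0.1381$, and the bounds on $m$, $q$ and $w/(m/t-w)$ follow.

Multiplying power series shows that $y/\artanh y\le1-y^2/3-4y^4/45$ on $(-1,1)$. Also $\int\sech^2(u)\cosh(ru)\,du=\pi r/\sin(\pi r/2)$, which is at most $2.0214$ for $r=t\tau=0.1605$. Therefore
\[\frac\gamma\tau=\int\frac{\tanh u}u\sech^2(u)\,\varphi(t-\tau u)\,du
\le\varphi(t)\bigg(\int_{-1}^1\frac{y\,dy}{\artanh y}+0.0214\bigg)\le1.764\,\varphi(t)\le0.0713.\]

Now let $t$ increase. Then $m$ increases. Both $w$ and $\gamma$ decrease, being convolutions of even unimodal functions. The function $t\mapsto tw$ is log-concave, because $w$ is a convolution of log-concave functions. It exceeds $0.4$ at $t=1$, by the Taylor bound, and is less than $0.18$ at $t=2.14$. So it decreases on $[2.14,\infty)$, and so does $w/(m/t-w)=(m/(tw)-1)^{-1}$.
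\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:numbers}]
Lemma~\ref{l:amon} gives $\amon<0.1383$. Let $0<\alpha\le0.1381$. The function $t\mapsto\sA(t,\theta_\tau)$ is continuous, exceeds $\alpha$ at $t=2.14$, and tends to zero as $t\to\infty$. Choose $t\ge2.14$ with $\alpha<\sA(t,\theta_\tau)\le1.01\,\alpha$. By Lemma~\ref{l:point},
\[\kappa v=\frac w{(\alpha q)^{1/2}}\le\frac{1.005\,w}{m/t-w}\le0.2213.\]
It follows that $\lambda\le1.026\,\alpha\kappa^2=1.026/(\tau^2q)$, and so
\[\lambda\gamma\le\frac{1.026\cdot0.0713}{0.075\cdot0.9938}<0.99.\]
This verifies Condition~\ref{c:second}.
\end{proof}

\end{document}
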